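\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{ex}[defn]{Example}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{prob}{Problem}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\EE{{\mathbb E}}
\def\e{\epsilon}
\def\one{{\mathbf 1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Cum}{Cum}

\title[Prevalence of rapid mixing]{Almost Every Conservative $C^1$ Diffeomorphism Is Rapidly Mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Haar null sets, and their topological analogue introduced by Darji, allow one to ask how almost every dynamical system behaves. We show that almost every volume preserving $C^1$ diffeomorphism of a closed connected manifold of dimension at least two is mixing of all orders, faster than any power of time, and satisfies the central limit theorem for all H\"older functions. The same holds for symplectic diffeomorphisms. No hyperbolicity is assumed. Already on the sphere, the result becomes false if we ask for an exponential rate, if we replace $C^1$ by $C^{1+\alpha}$, or if we replace Haar null by meager. We end with some problems.
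\end{abstract}
\maketitle

\section{introduction}
One would like to know whether a conservative dynamical system, picked without any bias, behaves statistically like a sequence of independent trials. The groups of such systems are not locally compact and carry no Haar measure, so the question is usually asked in terms of category. Oxtoby and Ulam \cite{ou} proved that the generic volume preserving homeomorphism is ergodic. For very smooth diffeomorphisms this is false by KAM theory. For $C^1$ diffeomorphisms it was conjectured by Katok; see \cite[Problem 2]{bfp}. Bonatti and Crovisier \cite{bc} proved generic transitivity in this class. Avila, Crovisier and Wilkinson \cite{acw} proved that a generic volume preserving $C^1$ diffeomorphism of positive entropy is ergodic and weakly mixing. These theorems give neither mixing nor a rate of convergence to equilibrium.

A measure theoretic form of the question is made possible by the Haar null sets of Christensen \cite{christensen}. They were brought into dynamics by Hunt, Sauer and Yorke \cite{hsy}, and Mycielski \cite{myc} proposed using them to study how common ergodicity is. A subset of a Polish group $G$ is {\bf Haar null} if it lies in a Borel set $B$ such that, for some Borel probability measure $\nu$ on $G$, we have $\nu(aBb)=0$ for all $a,b\in G$. A property is {\bf prevalent}, or holds for {\bf almost every} element, if it fails only on a Haar null set. A set is {\bf Haar meager} if it lies in a Borel set $B$ such that, under some continuous map from a nonempty compact metric space into $G$, all the sets $aBb$ have meager preimages. Darji \cite{darji} introduced this notion for abelian groups and showed that Haar meager sets are meager; see \cite{drvv} for general groups. He asked for concrete examples which separate these notions of smallness, and for situations in which one of them implies another.

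In this paper we show that almost every volume preserving, or symplectic, $C^1$ diffeomorphism has correlations of all orders which decay at the rate
\[
\exp\big(-e^{\gamma\sqrt{\log n}}\big)
\]
for some $\gamma>0$. This is faster than every power of $n$, and the central limit theorem follows. In fact we construct one random diffeomorphism $k$, as close to the identity as we wish, such that $f\circ k$ almost surely has these properties for \emph{every} volume preserving Borel bijection $f$. A statement of this strength has no counterpart for category: on the sphere the diffeomorphisms which fail to mix at this rate form a comeager set. They are thus a natural Haar null set which is not Haar meager, as requested in \cite[Problem 4]{darji}. What does transfer to category is weak mixing, which fails only on a Haar meager set.

The closest quantitative results are of two kinds. Under hyperbolicity assumptions, typical rapid mixing was studied by Dolgopyat \cite{dol}. When an independent random diffeomorphism is applied at every step, fast mixing can be derived from the motion of pairs of points \cite{dkk}; see also \cite{dd}. We use pairs of points too, but we iterate a single map, so an orbit keeps meeting randomness which it has already used. The need to control such returns in a proof of prevalence is familiar from the work of Kaloshin and Hunt \cite{kh}. We also borrow Hopf's idea of comparing the past of a point with its future, the sprinkling method of percolation theory, and the double sampling argument of Vapnik and Chervonenkis \cite{vc}.

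Section 2 contains the main theorem and its proof. In Section 3 we discuss the limits of the theorem and pose some problems.

\section{main results}
Throughout, $M$ is a closed connected smooth manifold of dimension $d\ge2$ and $\mu$ is a probability measure on $M$ with smooth positive density. The Polish group $G$ is either the group of all $\mu$-preserving $C^1$ diffeomorphisms or, when $\mu$ is the normalized volume of a symplectic form, the group of all $C^1$ symplectomorphisms. It carries the $C^1$ topology. All functions are real valued.

Recall that the joint cumulant of bounded random variables $Z_1,\dots,Z_q$ is
\[
\Cum(Z_1,\dots,Z_q)=\sum_{\mathcal P}(-1)^{|\mathcal P|-1}(|\mathcal P|-1)!\prod_{B\in\mathcal P}\EE\prod_{j\in B}Z_j ,
\]
where $\mathcal P$ runs over the partitions of $\{1,\dots,q\}$. For $q=2$ it is the covariance. It vanishes if the variables split into two nonempty independent families.

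\begin{defn}
Let $\gamma>0$ and $\rho(n)=\exp(-e^{\gamma\sqrt{\log(n+1)}})$. A $\mu$-preserving Borel bijection $g$ of $M$ is {\bf rapidly mixing} (with exponent $\gamma$) if for every $q\ge2$ and $0<\alpha\le1$ there is $C$ such that
\begin{equation}\label{rapid}
\big|\Cum(\phi_1\circ g^{n_1},\dots,\phi_q\circ g^{n_q})\big|\le C\rho(n_q-n_1)\prod_{j=1}^q\|\phi_j\|_{C^\alpha}
\end{equation}
for all $\alpha$-H\"older functions $\phi_j$ and all integers $n_1\le\dots\le n_q$. The cumulant is taken with respect to $\mu$.
\end{defn}

\begin{thm}\label{main}
For every neighborhood $\mathcal U$ of the identity in $G$ there are $\gamma>0$ and a Borel probability measure $\nu$ with compact support in $\mathcal U$ which have the following property. If $f$ is any $\mu$-preserving Borel bijection of $M$, then $f\circ k$ is rapidly mixing with exponent $\gamma$ for $\nu$-almost every $k$.
\end{thm}

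\begin{cor}\label{prevalent}
Almost every $g\in G$ is rapidly mixing. For such $g$, for all H\"older functions $\phi,\phi_1,\dots,\phi_q$ and for $n_1\le\dots\le n_q$,
\[
\int\prod_{j=1}^q\phi_j\circ g^{n_j}\,d\mu=\prod_{j=1}^q\int\phi_j\,d\mu+O\Big(\rho\big(\min_j(n_{j+1}-n_j)\big)\Big),
\]
and $n^{-1/2}\sum_{0\le t<n}(\phi\circ g^t-\int\phi\,d\mu)$ converges in law to the centered normal distribution with variance $\sum_{t\in\Z}\Cov(\phi,\phi\circ g^t)\ge0$. Moreover, the elements of $G$ which are not weakly mixing form a Haar meager set, and hence a meager set.
\end{cor}

\begin{proof}
For fixed $q,\alpha,C$, condition \eqref{rapid} defines a closed subset of $G$, and rational $\alpha$ suffice. So the set $B$ of elements which are not rapidly mixing with exponent $\gamma$ is Borel. It is invariant under conjugation. Hence $k\in aBb$ if and only if $b^{-1}a^{-1}k\in B$, and Theorem~\ref{main} gives $\nu(aBb)=0$.

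The displayed estimate follows on writing the moment as a sum of products of cumulants. By \eqref{rapid}, each cumulant of $\sum_{t<n}\phi\circ g^t$ is $O(n)$. After normalization the cumulants of order at least three tend to zero and the variance converges. The method of moments gives the limit law (compare \cite{bg}).

The elements which are not weakly mixing form an $F_\sigma$ set \cite{halmos} contained in $B$. A closed $\nu$-null set is nowhere dense in the support of $\nu$. Thus the inclusion of this support in $G$ witnesses that our set is Haar meager.
\end{proof}

The rest of the section proves Theorem~\ref{main}. The map $k$ will be a composition of independent perturbations, one for each dyadic scale. We first show that orbits of $f\circ k$ seldom return close to themselves and that nearby orbits separate quickly. It follows that, once a very small noise is added, the long time transition operator is close to one of low rank. There are then so few candidates for an almost invariant set that we can rule all of them out by resampling a sparse part of $k$. Finally we remove the noise.

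We begin with the construction of $\nu$. Fix a Riemannian metric whose volume is proportional to $\mu$, and write $|x-y|$ for the distance. After scaling the metric, we may assume that on balls of radius $100$ the exponential maps are $2$-bi-Lipschitz with Jacobian between $0.99$ and $1.01$. The constants $c,C>0$, and those implied by $\lesssim$ and $\asymp$, depend only on $M$, $\mu$ and the fixed choices made in this construction. They never depend on $f$.

Choose smooth divergence free vector fields $v_1,\dots,v_d$, compactly supported in $(-4,4)^d$, which equal the coordinate fields on $[-3,3]^d$. In the symplectic case choose them Hamiltonian. Given $0<\e\le1$ and $t\in[-1,1]^d$, let $h_t$ be the time $\e$ map of $\sum t_jv_j$. Then $h_t^{\pm1}(y)=y\pm\e t$ on $[-2,2]^d$.

Take finitely many charts in which $\mu$ is a multiple of Lebesgue measure (Darboux charts in the symplectic case), and compact subsets of them which cover $M$. Fix a small $\sigma>0$. For $i\ge1$, a {\bf cell of level $i$} is a cube $Q=\sigma2^{-i}(z+(-4,4)^d)$, $z\in\Z^d$, in one of the charts, which meets the corresponding compact set. Its {\bf core} is $Q^\circ=\sigma2^{-i}(z+(-1,1)^d)$. If $\sigma$ is small, such a cell has diameter at most $2^{-i}/4$ and measure $\asymp2^{-id}$. There is $0<\beta<1/8$ such that every ball of radius $2\beta2^{-i}$ lies in a core of level $i$. Sorting by the chart and by $z$ modulo $8$, we divide the cells of each level into $L$ {\bf layers} of pairwise disjoint cells, where $L$ does not depend on $i$.

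Let $\e_i=\e_0i^{-2}$, with $\e_0$ small. To the cells we attach independent random variables $\omega_Q=(t,t')$, uniform on $[-1,1]^{2d}$. For $Q$ of level $i$, let $h_Q$ be the copy of $h_t\circ h_{t'}^{-1}$ on $Q$, with $\e=\e_i$, extended by the identity. The map of a layer is the composition of its commuting maps $h_Q$. Let $k_i$ be the composition of the maps of the $L$ layers of level $i$ in a fixed order, and put
\[
k=\lim_{n\to\infty}k_1\circ k_2\circ\dots\circ k_n .
\]
The map $k_i$ moves points by $O(\e_i2^{-i})$, is at $C^1$ distance $O(\e_i)$ from the identity, and has second derivatives $O(2^i)$. So $k_1\circ\dots\circ k_n$ has bounded first derivatives and second derivatives $O(2^n)$, and consecutive compositions are at $C^1$ distance $O(\e_{n+1})$. Thus the limit exists in $C^1$, uniformly in $\omega=(\omega_Q)$, and belongs to $\mathcal U$ if $\e_0$ is small. Its law $\nu$ has compact support. We also take $\e_0$ so small that
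\begin{equation}\label{move}
L\sum_{j\ge i}\ \sup\{|h_Q(x)-x|: Q\text{ of level }j,\ x\in M,\ \omega_Q\}<\beta2^{-i}\qquad(i\ge1).
\end{equation}

For $Q$ of level $i$ let $Q^+$ be the open $2^{-i}/4$-neighborhood of $Q$. We say that $x$ {\bf reads} $Q$ if $x\in Q^+$. By \eqref{move}, $k(x)$ depends only on $x$ and on the variables of the cells read by $x$. A point reads $O(1)$ cells of each level. Two points at distance at least $2^{-i}$ read no common cell of level $i$ or higher.

From now on $f$ is fixed and $g=f\circ k$.

\begin{lem}\label{local}
{\rm(a)} For each $x$, the laws of $k_i(x)$ and $k_i^{-1}(x)$ have densities $\lesssim(2^i/\e_i)^d$ with respect to $\mu$.

{\rm(b)} If $Q$ has level $i$, $F\in L^2(\mu)$, and $\bar F$ is the mean of $F$ on $Q^\circ$, then
\[
\int_{Q^\circ}|F-\bar F|^2\,d\mu\lesssim\e_i^{-2}\int_Q\Var F(h_Qy)\,d\mu(y).
\]
\end{lem}

\begin{proof}
(a) Choose $Q$ with $B(x,2\beta2^{-i})\subseteq Q^\circ$. By \eqref{move}, the point is still in $Q^\circ$ when the layer of $Q$ acts. It is then translated in the chart by $\pm\sigma2^{-i}\e_i(t-t')$. The remaining layers preserve $\mu$ and are independent of $\omega_Q$.

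(b) We work in the model cube, with $\e=\e_i$. Conditioning on $t'$ and changing variables, we see that the integral on the right is at least $\frac12\int\EE|F(h_ty)-F(h_{t''}y)|^2dy$, where $t''$ is an independent copy of $t$. This is $\gtrsim$ the average over $z\in[-\e,\e]^d$ of $\int_{(-1,1)^d}|F(y+z)-F(y)|^2dy$. Now divide the segment between two points of $(-1,1)^d$ into $\lceil2/\e\rceil$ equal parts, apply the Cauchy--Schwarz inequality, and integrate over the two points.
\end{proof}

Consider an experiment with finitely many steps. It starts from points independent of $\omega$, and at each step it applies $g$ to one point, or to a pair of points, already obtained. To {\bf refresh} a level at a step is to replace the variables of that level by a new independent copy, for that step only. Suppose that the levels to be refreshed at each step are prescribed in advance. A {\bf conflict} is a cell which is read at two different steps and whose level is to be refreshed at one of them. This makes sense in both the original and the refreshed experiment.

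\begin{lem}\label{refresh}
The two experiments can be coupled so that either both have a conflict, or neither has one and they produce the same points.
\end{lem}

\begin{proof}
Take an independent copy $\omega^{(t)}$ of $\omega$ for each step $t$. In the original experiment, assign to $Q$ the value $\omega_Q^{(t)}$, where $t$ is the first step which reads $Q$. In the refreshed experiment, a step $t$ which reads $Q$ and refreshes its level uses $\omega_Q^{(t)}$. The other steps which read $Q$ use $\omega^{(u)}_Q$, where $u$ is the first of them. The cells read at a step are determined by the past, so both experiments have the correct laws. They agree until a step whose cells create a conflict in both.
\end{proof}

Our next goal is to estimate close returns. Let $J$ be a large integer and put
\[
r=2^{-J}.
\]
Let $x_0,y_0$ be points with law $\mu$, independent of each other and of $\omega$, and put $x_t=g^tx_0$, $y_t=g^ty_0$. For $m,n\ge0$ and $a,b\ge r$ let
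\[
\mathcal E=\{|x_0-y_0|<a,\ |x_m-y_n|<b\},\qquad p(m,n;a,b)=\PP(\mathcal E).
\]
For $0\le j<n$, the {\bf depth} $\iota(j)$ is the least $i\in\{1,\dots,J\}$ such that $y_j$ is at distance at least $2^{-i}$ from all the points $x_l$, $0\le l<m$, and $y_l$, $0\le l<n$, $l\ne j$. If there is no such $i$, we put $\iota(j)=J+1$. Thus, if $\iota(j)\ge i\ge2$, one of these points is at distance less than $2^{1-i}$ from $y_j$.

\begin{lem}\label{pivot}
Let $0\le j<n$ and $1\le i\le J+1$.

{\rm(a)} If the event $\mathcal H$ is determined by $x_0,\dots,x_m,y_0,\dots,y_j$, then
\[
\PP(\mathcal E,\ \iota(j)=i,\ \mathcal H)\lesssim J^{2d}(b2^i)^d\,\PP(|x_0-y_0|<a,\ \mathcal H).
\]
In particular, $\PP(\mathcal E,\ \iota(j)=1)\lesssim J^{2d}(ab)^d$.

{\rm(b)} If $z,z'$ are two terms of the list $x_0,\dots,x_m,y_j,\dots,y_n$, then
\begin{multline*}
\PP(\mathcal E,\ \iota(j)=i,\ |z-z'|<2^{1-i})\\
\lesssim J^{2d}(a2^i)^d\,\PP(|x_m-y_n|<b,\ |z-z'|<2^{2-i}).
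\end{multline*}
\end{lem}

\begin{proof}
For $i=J+1$ both claims are trivial, because $a,b\ge r$. Let $i\le J$. Refresh level $i$ at the step from $y_j$ to $y_{j+1}$, and call the map used there $g'$. There is no conflict when $\iota(j)=i$. By Lemma~\ref{refresh} we may pass to the refreshed experiment and then drop the condition on the depth.

Given $\omega,x_0,y_0$, the point $y_n=g^{n-j-1}g'(y_j)$ has density $\lesssim J^{2d}2^{id}$ by Lemma~\ref{local}(a). This proves (a).

For (b), note that $(x_m,y_n)$ has law $\mu\times\mu$ and is independent of $(\omega,g')$, since all our maps preserve $\mu$. Let $\tilde y=g^{-1}y_{j+1}$. The list $x_0,\dots,x_m,\tilde y,y_{j+1},\dots,y_n$ is determined by $\omega,x_m,y_n$, and it has the same law as the list in (b) has in the original experiment. In $g^{-1}g'$ the map $f$ and the levels below $i$ cancel, so $|\tilde y-y_j|<2^{-i}$ by \eqref{move}. Finally, given $\omega,x_m,y_n$, the point $y_0=g^{-j}(g')^{-1}y_{j+1}$ has density $\lesssim J^{2d}2^{id}$.
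\end{proof}

Let $\Lambda(u)$ be the least number $\ge1$ such that $p(m,n;a,b)\le\Lambda(u)(ab)^d$ whenever $m\ne n$, $m+n\le u$ and $a,b\ge r$.

\begin{lem}\label{returns}
We have $\Lambda(u)\le\exp(C\log^2(u+J))$. Moreover,
\begin{equation}\label{loop}
\PP(|y_0-y_n|<a)\lesssim\Lambda(n)a^d\qquad(n\ge1,\ a\ge r).
\end{equation}
\end{lem}

\begin{proof}
For $a\le1$ we have $a^d\,\PP(|y_0-y_n|<a)\lesssim p(0,n;a,2a)$, which gives \eqref{loop}. For $a>1$ it is trivial.

Now let $m<n$, $u=m+n$ and $j=\lfloor n/2\rfloor$. The part of $\mathcal E$ on which $\iota(j)=1$ has probability $\lesssim J^{2d}(ab)^d$. If $\iota(j)=i\ge2$, then $u\ge2$ and some other point $z$ is within $2^{1-i}$ of $y_j$. There are four cases.
\begin{itemize}
\item If $z=y_l$ with $l<j$, use Lemma~\ref{pivot}(a) and \eqref{loop} for the time $j-l$.
\item If $z=y_l$ with $l>j$, use Lemma~\ref{pivot}(b) and \eqref{loop} for the time $l-j$.
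\item If $z=x_l$ with $l\ne j$, use Lemma~\ref{pivot}(a) and bound $p(l,j;a,2^{1-i})$ by the definition of $\Lambda$.
\item If $z=x_j$, use Lemma~\ref{pivot}(b) and bound $p(m-j,n-j;2^{2-i},b)$ in the same way.
\end{itemize}
In the first two cases we also use that $x_0$, respectively $x_m$, is independent of the orbit of $y_0$. The relevant lengths $|l-j|$, $l+j$ and $m+n-2j$ are at most $3u/4$. In each case the powers of $2^i$ cancel, and we get a bound $\lesssim J^{2d}\Lambda(3u/4)(ab)^d$. Summing over $i$ and $z$, we obtain
\[
\Lambda(u)\le CuJ^{2d+1}\Lambda(3u/4)\qquad(u\ge1).
\]
Since $\Lambda(u)=1$ for $u<1$, iteration completes the proof.
\end{proof}

We would like the same bound when $m=n$ is large. For this we need to know that nearby orbits separate. Put $T_0=J^8$.

\begin{lem}\label{separate}
Let $2\le i\le J+1$, $a=2^{1-i}$, and let $W$ be an interval of $T_0$ nonnegative integers. Then
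\[
\PP\big(|x_0-y_0|<r\text{ and }|x_t-y_t|<a\text{ for all }t\in W\big)\lesssim T_0^2\Lambda(T_0)(ra)^d.
\]
\end{lem}

\begin{proof}
By \eqref{loop}, the part of the event on which $|x_t-x_{t'}|<3a$ for distinct $t,t'\in W$ satisfies this bound. So does the part on which $|x_t-y_t|<r^2$ for some $t\in W$, as its probability is $\lesssim T_0r^{2d}$. On what remains, the pair stays in
\[
\Omega=\{(x,y):r^2\le|x-y|<a\}
\]
during $W$, and points belonging to different times of $W$ are at least $a$ apart. It suffices to show that this has probability at most $r^{2d}$.

By stationarity we may assume that $W$ begins at $0$. Move the pair in a single step, and refresh the levels $i,\dots,2J+2$ at every step. There is no conflict on our event, so we may pass to the refreshed experiment. Given the other levels, the pair is now a Markov chain. Its transition operator on $L^2(\mu\times\mu)$ is $U_1\Pi_1\cdots\Pi_KU_2$, where $K\lesssim J$, and the factors are as follows. The unitary operators $U_1$ and $U_2$ are given by composition, in both coordinates, with the levels above $2J+2$ and with $f\circ k_1\circ\dots\circ k_{i-1}$ respectively. Each $\Pi_j$ has the form $\Pi F(x,y)=\EE F(\lambda x,\lambda y)$, where $\lambda$ is the map of a refreshed layer. Because $h_Q$ has the form $h_t\circ h_{t'}^{-1}$, we have $\Pi=V^*V$ for a contraction $V$. Thus $0\le\Pi\le1$.

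By \eqref{move}, $U_1^{-1}$ takes functions vanishing off $\Omega$ to functions vanishing off $\Omega'=\{r^2/2\le|x-y|<2a\}$. We claim that
\begin{equation}\label{gap}
\|\Pi_K\cdots\Pi_1F\|\le(1-cJ^{-6})\|F\|\quad\text{if $F$ vanishes off }\Omega'.
\end{equation}
Taking adjoints, we then see that the chain stays in $\Omega$ during $W$ with probability at most $(1-cJ^{-6})^{T_0-1}\le r^{2d}$, as required.

To prove \eqref{gap}, put $e_j(F)=\|F\|^2-\|\Pi_jF\|^2=\iint\Var F(\lambda x,\lambda y)$. When $y$ lies in a cell $Q$ of the layer and $x\notin Q$, condition on the other cells and change the variable $x$. This gives
\begin{equation}\label{energy}
e_j(F)\ge\sum_{Q\text{ in the layer}}\int_{x\notin Q}\int_{y\in Q}\Var F(x,h_Qy)\,d\mu(y)\,d\mu(x).
\end{equation}
Fix $x$ and let $\Omega_l=\{y:2^{-l-1}\le|x-y|<2^{-l}\}$. The function $F(x,\cdot)$ vanishes outside the annuli with $i-2\le l\le2J$. For such $l$ let $v_l(x)$ be the sum of $\int_Q\Var F(x,h_Qy)\,d\mu(y)$ over the cells $Q$ of level $l+2$ which do not contain $x$.

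Consider the cores of level $l+2$ which contain a ball of radius $2\beta2^{-l-2}$ centered in $\Omega_l\cup\Omega_{l-1}$. There are $O(1)$ of them, they cover this set, and their cells do not contain $x$. Since $d\ge2$, the set is connected. So any two of these cores are joined by a chain of them in which consecutive ones overlap in measure $\gtrsim2^{-ld}$. By Lemma~\ref{local}(b), $F(x,\cdot)$ is within $CJ^2v_l(x)^{1/2}$ of a constant in $L^2(\Omega_l\cup\Omega_{l-1})$. As $\mu(\Omega_l)\le\mu(\Omega_{l-1})/3$, it follows that
\[
\|F(x,\cdot)\|_{L^2(\Omega_l)}\le3^{-1/2}\|F(x,\cdot)\|_{L^2(\Omega_{l-1})}+CJ^2v_l(x)^{1/2}.
\]
Take the $\ell^2$ norm in $l$, absorb the first term on the right, square, and integrate in $x$. By \eqref{energy} we obtain $\|F\|^2\lesssim J^4\sum_je_j(F)$.

Finally let $F_0=F$, $F_j=\Pi_jF_{j-1}$ and $e=\|F\|^2-\|F_K\|^2=\sum_je_j(F_{j-1})$. Since $0\le\Pi_j\le1$, we have $\|F_j-F_{j-1}\|^2\le e_j(F_{j-1})$. Hence $\|F-F_{j-1}\|\le\sqrt{Ke}$. As $e_j^{1/2}$ is a seminorm dominated by the norm, $e_j(F)\le4Ke$. Therefore $\|F\|^2\lesssim J^4K^2e\lesssim J^6e$, which is \eqref{gap}.
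\end{proof}

\begin{lem}\label{diagonal}
Let $T=(2J+3)T_0$. Then $p(T,T;r,r)\le\exp(C\log^2J)\,r^{2d}$.
\end{lem}

\begin{proof}
Divide $\{0,\dots,T-1\}$ into $2J+3$ intervals of length $T_0$. The minimum of $\iota$ has the same value $i$ on three of them, say $W_-<W<W_+$. Choose $j_\pm\in W_\pm$ with $\iota(j_\pm)=i$. If $i=1$, use Lemma~\ref{pivot}(a). Otherwise each $y_t$, $t\in W$, has another point within distance $2^{1-i}$, and one of the following holds.
\begin{itemize}
\item For some $t\in W$ this point is $y_l$ with $l>t$. Use Lemma~\ref{pivot}(b) with $j=j_-$, and then \eqref{loop}.
\item For some $t\in W$ it is $y_l$ with $l<t$, or $x_l$ with $l\ne t$. Use Lemma~\ref{pivot}(a) with $j=j_+$, and then Lemma~\ref{returns}.
\item For every $t\in W$ it is $x_t$. Use Lemma~\ref{pivot}(a) with $j=j_+$, and then Lemma~\ref{separate}.
\end{itemize}
Each choice of $i,W,j_\pm,t,l$ contributes at most $J^C\Lambda(2T)r^{2d}$, and there are at most $J^C$ choices.
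\end{proof}

We now add a small noise. Let $U\phi=\phi\circ g$. Let $g'$ be obtained from $g$ by refreshing level $J$, and put
\[
S\phi(x)=\EE\big[\phi(g^{-1}g'x)\mid\omega\big].
\]
The operator $S$ depends only on the levels $\ge J$ of $\omega$. By Lemma~\ref{local}(a) and \eqref{move}, it has a doubly stochastic kernel which is $\lesssim J^{2d}r^{-d}$ and vanishes when $|x-y|\ge r/4$.

For fixed $\omega$, let $(X_t)_{t\in\Z}$ be the Markov chain in which every $X_t$ has law $\mu$, and $X_{t+1}$ is obtained from $X_t$ by applying $g$ and then, if $T$ divides $t+1$, jumping according to $S$. We write $\PP_\omega$ and $\EE_\omega$ for its law and expectation. Let $Y_t=g(X_{t-1})$ be the position before the possible jump. Then $|X_t-Y_t|<r/4$, and $(Y_t)$ is an orbit of $g$ with level $J$ refreshed at the times divisible by $T$. Put
\[
A=U^TS,\qquad m=dJ+3,\qquad P=A^{2m},\qquad R=2mT.
\]
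Thus $R\le J^C$, and $P$ is the transition operator from $X_{-R}$ to $X_0$ and from $X_0$ to $X_R$.

\begin{lem}\label{good}
There is a constant $C_1\ge1$ such that, with $N=\exp(C_1\log^2J)$, the following hold with probability at least $1-J^{-4}$ when $J$ is large.

{\rm(a)} For $1\le i<J$ we have $\sum_{0<|t|\le R}\PP_\omega(|X_0-X_t|<2^{-i})\le N2^{-id}$.

{\rm(b)} Each of the families $\{P\one_\Psi\}$ and $\{P^*\one_\Psi\}$, where $\Psi$ runs over the Borel sets, contains an $r^d$-net for the $L^2$ norm with at most $\exp(N^2)$ elements.
\end{lem}

\begin{proof}
By Lemma~\ref{refresh} and \eqref{loop}, the sequence $(Y_t)_{|t|\le R}$ can be coupled with a true orbit so that they differ with probability $\lesssim R^2\Lambda(2R)r^d$. So the expectation of the sum in (a) is $\lesssim R^3\Lambda(2R)2^{-id}$.

The kernels of $S^*S$ and $SS^*$ are $\lesssim J^{2d}r^{-d}$ and vanish when $|x-y|\ge r$. The Hilbert--Schmidt norm of $A^2$ satisfies
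\[
\|A^2\|_{HS}^2=\|SU^TS\|_{HS}^2=\iint(S^*S)(x,y)\,(SS^*)(g^Tx,g^Ty)\,d\mu(x)\,d\mu(y).
\]
Its expectation is therefore $\lesssim J^{4d}r^{-2d}p(T,T;r,r)$. By Lemmas \ref{returns} and~\ref{diagonal} and Markov's inequality, we can choose $C_1$ so that both (a) and $\|A^2\|_{HS}^2\le N$ hold with the required probability.

In that case $A^2=A_1+A_2$, where $A_1$ has rank at most $4N$ and $\|A_2\|\le1/2$. Then $P-A_2^m$ has rank at most $4Nm$ and norm at most $2$, while $\|A_2^m\|\le r^d/8$. So an $r^d$-separated subset of the image of the unit ball under $P$, or under $P^*$, has at most $(Cr^{-d})^{4Nm}\le\exp(N^2)$ elements.
\end{proof}

Note that $N$ grows faster than every power of $J$, while $N=r^{-o(1)}$. The next lemma is the heart of the proof. It says that no set of measure between $r$ and $1/2$ can trap the chain. For Borel sets $\Psi_-,\Psi_+$ put
\[
D_\omega(\Psi_-,\Psi_+)=\PP_\omega\big(\one_{\Psi_-}(X_{-R})\ne\one_{\Psi_+}(X_R)\big)=\int\Gamma(P^*\one_{\Psi_-},P\one_{\Psi_+})\,d\mu,
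\]
where $\Gamma(u,v)=u(1-v)+v(1-u)$. On $[0,1]^2$ the function $\Gamma$ is $1$-Lipschitz in each variable and at least $\min(v,1-v)$. It is at least $1/2$ if exactly one of $u,v$ exceeds $1/2$.

\begin{lem}\label{leak}
For large $J$, with probability at least $1-J^{-2}$, we have
\[
D_\omega(\Psi_-,\Psi_+)\ge N^{-20}\mu(\Psi_+)
\]
for all Borel sets $\Psi_-,\Psi_+$ with $r\le\mu(\Psi_+)\le1/2$.
\end{lem}

\begin{proof}
By continuity, the sets may be taken from a countable dense subfamily of the measure algebra, and the nets of Lemma~\ref{good} may be chosen greedily from this family. Hence all the events below are measurable.

Fix a power $\delta$ of $2$ with $r\le\delta\le1/4$. Call $\omega$ \emph{bad} if the inequality fails for some sets with $\delta\le\mu(\Psi_+)\le2\delta$. It suffices to show that $\omega$ is bad with probability at most $4J^{-4}$. Choose a level $I$ such that $s=2^{-I}$ satisfies $s^d\asymp\delta N^{-20}$. Then $1\le I<J$ for large $J$. In this proof all cells have level $I$.

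Let $(\omega_Q^*)$ be an independent copy of the variables of level $I$. Independently of these and of $\omega$, \emph{select} each cell with probability $1/N$, independently of the other cells. Let $\xi_Q$ be the indicator that $Q$ is selected. Let $\omega'$ be obtained from $\omega$ by using $\omega_Q^*$ on the selected cells. Then $\omega'$ has the same law as $\omega$, it is independent of $\xi$, and it has the same operator $S$. For the rest of this proof, primes refer to $\omega'$.

Let $\pi_Q$ be the composition of all the layers which act before the layer of $Q$ in $k$, including those of higher levels. Let $h_Q^*$ be the map given by $\omega^*_Q$, and put
\[
V_Q=\pi_Q^{-1}(Q),\qquad \theta_Q=\pi_Q^{-1}h_Q^{-1}h_Q^*\pi_Q,\qquad O_Q=(h_Q\pi_Q)^{-1}(Q^\circ).
\]
Then $\theta_Q$ is a measure preserving bijection of $V_Q\subseteq Q^+$, and each point lies in at most $L$ of the sets $V_Q$. By \eqref{move}, each ball of radius $\beta s$ lies in some $O_Q$. If $x\in V_Q$ and $Q$ is the only selected cell read by $x$, then $g'(x)=g(\theta_Qx)$.

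In the first two steps we fix $\omega$ satisfying the conclusions of Lemma~\ref{good}. We take $F^-$ from the net for $P^*$ and $F^+$ from the net for $P$, and put $E^\pm=\{F^\pm>1/2\}$. We assume that the pair $(F^-,F^+)$ is \emph{admissible}, meaning that $\delta/2\le\mu(E^+)\le3/4$.

\smallskip
\emph{Step 1: resampling makes the past and the future disagree in many cells.} Let $m_Q=\mu(E^+\cap O_Q)/\mu(O_Q)$ and $e=\sum_Qm_Q(1-m_Q)$. We claim that $e\gtrsim N^{10}$. Let $u(x)$ be the average of $\one_{E^+}$ with weight $(\beta s-|x-y|)_+\,d\mu(y)$. For almost every $x$,
\[
|u(x)-\one_{E^+}(x)|+s|\nabla u(x)|\lesssim s^{-d}\int_{B(x,\beta s)}|\one_{E^+}(y)-\one_{E^+}(x)|\,d\mu(y).
\]
Any two points at distance less than $\beta s$ lie in a common $O_Q$. Hence
\[
\|u-\one_{E^+}\|_1+s\|\nabla u\|_1\lesssim s^de.
\]
If $s^de\ge c\delta$ for a suitable small $c$, then $e\gtrsim N^{20}$. Otherwise each of the sets $\{u\ge2/3\}$ and $\{u\le1/3\}$ has measure at least $\delta/4$. The Sobolev inequality $\inf_{a\in\R}\|u-a\|_{d/(d-1)}\lesssim\|\nabla u\|_1$ on the connected manifold $M$ then gives $e\gtrsim(\delta s^{-d})^{(d-1)/d}\gtrsim N^{10}$. This proves the claim.

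Now put
\[
H_Q=\{x\in V_Q:\one_{E^-}(x)\ne\one_{E^+}(\theta_Qx)\},\qquad a_Q=s^{-d}\mu(H_Q),\qquad\Phi=\sum_Qa_Q.
\]
The $a_Q$ are independent, nonnegative and $O(1)$. Applying Lemma~\ref{local}(b) to $\one_{E^+}\circ(h_Q\pi_Q)^{-1}$, we get
\[
\EE a_Q\ge s^{-d}\int_{V_Q}\Var\one_{E^+}(\theta_Qx)\,d\mu(x)\gtrsim J^{-4}m_Q(1-m_Q).
\]
So $\EE\Phi\gtrsim J^{-4}N^{10}$. By Chernoff's inequality, $\Phi\ge N^9$ except with probability $\exp(-N^9)$.

\smallskip
\emph{Step 2: the selected cells interfere little with one another.} Fix also $\omega^*$ with $\Phi\ge N^9$. For $x\in V_Q$ and a cell $Q'$ let
\begin{multline*}
w_{Q,Q'}(x)=\one_{\{Q'\ne Q\}}\one_{(Q')^+}(x)+\sum_{-R\le t<0}\PP_\omega\big(X_t\in(Q')^+\mid X_0=x\big)\\
+\sum_{0<t\le R}\PP_\omega\big(X_t\in(Q')^+\mid X_0=\theta_Qx\big),
\end{multline*}
and let $w(Q,Q')=s^{-d}\int_{H_Q}w_{Q,Q'}\,d\mu$. We have
\begin{equation}\label{sums}
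\sum_{Q'}w(Q,Q')\lesssim Ra_Q,\qquad\sum_Qw(Q,Q')\lesssim R,\qquad\sum_Qw(Q,Q)\lesssim N.
\end{equation}
The first bound holds because a point reads $O(1)$ cells. For the other two, enlarge $H_Q$ to $V_Q$, remove $\theta_Q$ by a change of variables, and use the bounded overlap of the $V_Q$. The second bound then follows because $X_t$ has law $\mu$, and the third from Lemma~\ref{good}(a).

Consider the following function of $\xi$:
\[
Z=\sum_Q\xi_Q\Big(\frac{a_Q}2-\sum_{Q'}\xi_{Q'}w(Q,Q')\Big).
\]
By \eqref{sums}, $\EE Z\ge\Phi/(2N)-CR\Phi/N^2-C\ge\Phi/(3N)$. Changing $\xi_Q$ changes $Z$ by at most $c_Q=a_Q+\sum_{Q'}(w(Q,Q')+w(Q',Q))$. By \eqref{sums} again, $c_Q\lesssim R$ and $\sum c_Q\lesssim R\Phi$. The bounded differences inequality \cite{mcd} states that $\PP(Z\le\EE Z-v)\le\exp(-2v^2/\sum c_Q^2)$ for $v>0$. Hence
\[
\PP\big(Z<\Phi/(4N)\big)\le\exp\big(-c\Phi/(NR)^2\big)\le\exp(-N^6).
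\]

There are at most $\exp(2N^2)$ pairs $(F^-,F^+)$. Let $\mathcal G$ be the event that $\omega$ satisfies the conclusions of Lemma~\ref{good} and that $Z\ge N^8/4$ for every admissible pair. We have shown that $\PP(\mathcal G^c)\le2J^{-4}$.

\smallskip
\emph{Step 3: if $\omega'$ is bad, then $\mathcal G$ fails with conditional probability at least $1/2$.} Condition on a bad $\omega'$ and fix sets $\Psi_\pm$ which witness this. Then
\begin{equation}\label{small}
D':=D_{\omega'}(\Psi_-,\Psi_+)\le2\delta N^{-20}\lesssim s^d.
\end{equation}
The chains of $\omega$ and $\omega'$, started at the same point, can be coupled to agree until a selected cell is read. So $\int(P'\one_{\Psi_+}-P\one_{\Psi_+})_+\,d\mu$ is at most the probability that the chain of $\omega'$ reads a selected cell during $[0,R)$ and has $X_R\in\Psi_+$. Since $\xi$ is independent of $\omega'$, the conditional expectation of this quantity is $\lesssim R\delta/N$. The two functions have the same integral. Therefore, with conditional probability at least $1/2$,
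\begin{equation}\label{close}
\|P'\one_{\Psi_+}-P\one_{\Psi_+}\|_1\le CR\delta/N=o(\delta).
\end{equation}

Suppose that both \eqref{close} and $\mathcal G$ hold. Choose $F^-$ and $F^+$ from the nets within $r^d$ of $P^*\one_{\Psi_-}$ and $P\one_{\Psi_+}$. Since $\int\min(P'\one_{\Psi_+},1-P'\one_{\Psi_+})\,d\mu\le D'$, we get from \eqref{small} and \eqref{close} that
\[
\|\one_{E^+}-F^+\|_1=\int\min(F^+,1-F^+)\,d\mu=o(\delta).
\]
Thus $\mu(E^+)=\mu(\Psi_+)+o(\delta)$, and the pair is admissible.

Let $Q$ be selected and $x\in V_Q$. Run both chains backward from $x$. Run the chain of $\omega'$ forward from $x$, and that of $\omega$ forward from $\theta_Qx$. They can be coupled to agree at all nonzero times in $[-R,R]$, unless $x$ reads a second selected cell or the chain of $\omega$ reads a selected cell at one of those times. Consequently
\[
|(P')^*\one_{\Psi_-}(x)-P^*\one_{\Psi_-}(x)|+|P'\one_{\Psi_+}(x)-P\one_{\Psi_+}(\theta_Qx)|\le\sum_{Q'}\xi_{Q'}w_{Q,Q'}(x).
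\]
On $H_Q$ we have $\Gamma(F^-(x),F^+(\theta_Qx))\ge1/2$. Integrating over $H_Q$ and summing over the selected cells, we find
\begin{align*}
LD'&\ge\sum_Q\xi_Q\int_{H_Q}\Gamma\big((P')^*\one_{\Psi_-},P'\one_{\Psi_+}\big)\,d\mu\\
&\ge s^dZ-2Lr^d\ge s^d(N^8/4-2L).
\end{align*}
This contradicts \eqref{small} and completes Step 3.

It follows that $\PP(\omega'\text{ is bad})\le2\PP(\mathcal G^c)\le4J^{-4}$. As $\omega$ and $\omega'$ have the same law, the lemma is proved.
\end{proof}

The next lemma follows by the usual proof of Cheeger's inequality for Markov chains \cite{ls}. We include the argument because small sets are excluded from Lemma~\ref{leak}.

\begin{lem}\label{chain}
There is a constant $C_2$ such that the following holds for large $J$, with $\tau_J=\exp(C_2\log^2J)$. Suppose that $\omega$ satisfies the conclusion of Lemma~\ref{leak} and that $t'-t\ge\tau_J$. If $\Theta_-$ is a function of $(Y_u)_{u\le t}$ and $\Theta_+$ is a function of $(Y_u)_{u\ge t'}$, both bounded by $1$, then their covariance under $\PP_\omega$ is at most $8\sqrt r$ in absolute value.
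\end{lem}

\begin{proof}
Let $|\phi|\le1$, $\int\phi\,d\mu=0$ and $\|\phi\|_2^2\ge16r$. Let $a$ be a median of $\phi$, and put $u=\phi-a$ and $v=P^2u$. For $0<b<4$, apply Lemma~\ref{leak} with $\Psi_+=\{u>\sqrt b\}$ and $\Psi_-=\{v>\sqrt b\}$, in the form $D_\omega\ge N^{-20}(\mu(\Psi_+)-r)$. Do the same for $-u$ and $-v$. Integrating in $b$ gives
\[
\EE_\omega\big|(u|u|)(X_R)-(v|v|)(X_{-R})\big|\ge N^{-20}(\|u\|_2^2-8r)\ge\tfrac12N^{-20}\|u\|_2^2,
\]
since $\|u\|_2\ge\|\phi\|_2$. By the Cauchy--Schwarz inequality, the left side is at most
\[
2\|u\|_2\big(\EE_\omega|u(X_R)-v(X_{-R})|^2\big)^{1/2}=2\|u\|_2\big(\|\phi\|_2^2-\|P^2\phi\|_2^2\big)^{1/2}.
\]
Hence $\|P^2\phi\|_2^2\le(1-N^{-40}/16)\|\phi\|_2^2$. Let $j=\lceil16N^{40}J\rceil$. By iteration, $\|P^{2j}\phi\|_2\le4\sqrt r$ for every $\phi$ of mean zero with $|\phi|\le1$.

Choose $C_2$ so that $\tau_J\ge2jR+2T$. The transition operator from $Y_t$ to $Y_{t'}$ is then a product of $\mu$-preserving Markov operators, one of which is $P^{2j}$. Apply it to $\EE_\omega[\Theta_+\mid Y_{t'}]-\EE_\omega\Theta_+$, which has mean zero and is bounded by $2$, and use the Markov property.
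\end{proof}

It remains to remove the noise.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $H=\lceil\tau_J^2\rceil$. Both $H$ and $\Lambda(H)$ are $r^{-o(1)}$ as $J\to\infty$. For a fixed Borel function $\Theta$ on $M^{H+1}$, bounded by $1$, put
\[
\mathcal I(\omega)=\int\Theta(x,gx,\dots,g^Hx)\,d\mu(x),\qquad\mathcal I'(\omega)=\EE_\omega\Theta(Y_0,\dots,Y_H).
\]
Each of $\EE\mathcal I^2$, $\EE\mathcal I\mathcal I'$ and $\EE(\mathcal I')^2$ is the expected product of the values of $\Theta$ on two orbits with independent starting points. In these three experiments level $J$ is refreshed, at the times divisible by $T$, along neither, one or both of the orbits. A conflict requires two of the points to be within distance $r$. By \eqref{loop}, and since $(x_t,y_l)$ has law $\mu\times\mu$, this has probability $\lesssim H^2\Lambda(H)r^d$. Lemma~\ref{refresh} therefore gives
\begin{equation}\label{compare}
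\EE(\mathcal I-\mathcal I')^2\lesssim H^2\Lambda(H)r^d\le r^{2-o(1)}.
\end{equation}

Fix $q\ge2$ and let $l=\lfloor J/(10dq)\rfloor$. Fix a Borel partition of $M$ into $O(2^{ld})$ atoms of diameter at most $2^{-l}$. Consider the functions $\Theta(z_0,\dots,z_H)=\prod_{j=1}^q\one_{B_j}(z_{n_j})$, where the $B_j$ are atoms and $0\le n_j\le H$. There are at most $r^{-1/10-o(1)}$ such choices. By \eqref{compare}, the sum of $|\mathcal I-\mathcal I'|$ over all of them exceeds $\sqrt r$ with probability at most $r^{2/5-o(1)}$. By the Borel--Cantelli lemma, almost every $\omega$ has the following property: for every $q$ and all sufficiently large $J$, this sum is at most $\sqrt r$ and the conclusion of Lemma~\ref{leak} holds. Fix such an $\omega$.

Let $\|\phi_j\|_{C^\alpha}\le1$ and $0=n_1\le\dots\le n_q=n$. We may assume that $n$ is large in terms of $q$ and $\omega$, since bounded $n$ only affects the constant in \eqref{rapid}. Let $J$ be the largest integer with $\tau_J\le n/q$. Then $n<q\tau_{J+1}\le H$. Each $\phi_j$ is uniformly within $2^{-\alpha l}$ of a function which is bounded by $1$ and constant on atoms. Hence, for every $B\subseteq\{1,\dots,q\}$,
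\[
\Big|\int\prod_{j\in B}\phi_j\circ g^{n_j}\,d\mu-\EE_\omega\prod_{j\in B}\phi_j(Y_{n_j})\Big|\le\sqrt r+2q\,2^{-\alpha l}.
\]
Some gap $n_{a+1}-n_a$ is at least $\tau_J$. By Lemma~\ref{chain}, each of the moments of the chain in this display changes by at most $8\sqrt r$ if we make the variables with $j\le a$ independent of those with $j>a$. After this change the joint cumulant is zero. Since the cumulant is a polynomial in these moments,
\[
\big|\Cum(\phi_1\circ g^{n_1},\dots,\phi_q\circ g^{n_q})\big|\le C_q\,2^{-\alpha J/(10dq)}.
\]
Finally, $J+1\ge\exp\sqrt{\log(n/q)/C_2}$ by the choice of $J$. So \eqref{rapid} holds for all $q$ and $\alpha$, with any fixed positive $\gamma<C_2^{-1/2}$. Neither $\nu$ nor $C_2$ depends on $f$.
\end{proof}

\section{Remarks and Problems}
We first show that several natural strengthenings of Corollary~\ref{prevalent} are false. In the two examples $M$ is an orientable surface and $G$ is its group of $C^1$ symplectomorphisms. Recall that a nonempty open set is never Haar null.

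\begin{ex}\label{elliptic}
The maps with an elliptic fixed point form a nonempty open subset of $G$. None of them satisfies \eqref{rapid} with an exponentially decreasing function in place of $\rho$. Those which have a H\"older derivative are not rapidly mixing.
\end{ex}

\begin{proof}
Elliptic fixed points persist under $C^1$ perturbation, and a rotation of a small disc extends to a smooth element of $G$. Given such a point of $g$, take coordinates centered there in which $Dg(0)$ is a rotation. Fix a nonzero Lipschitz function $\psi\ge0$ which vanishes on a neighborhood $O$ of the point. The functions $\phi_a(x)=(a-|x|)_+$, for small $a>0$, have bounded Lipschitz norms. If $g^n$ maps the disc of radius $a$ into $O$, then $|\Cov(\phi_a,\psi\circ g^n)|$ is at least a constant times $a^3$. For every $\eta>0$ we have $|g(x)|\le e^\eta|x|$ near $0$, so we may take $a$ to be a constant times $e^{-\eta n}$. If $Dg$ is $\alpha$-H\"older, then $|g(x)|\le|x|+O(|x|^{1+\alpha})$, and we may take $a$ to be a constant times $n^{-1/\alpha}$.
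\end{proof}

\begin{ex}\label{category}
If $M$ is not a torus, then the rapidly mixing elements of $G$ form a meager set. Its complement is Haar null but not Haar meager.
\end{ex}

\begin{proof}
Newhouse \cite{newhouse} proved that a generic element of $G$ is Anosov or has a dense set of elliptic periodic points. The first alternative is possible only on the torus. By cutting off generating functions, a map with an elliptic periodic orbit can be $C^1$ approximated in $G$ by maps which are affine near that orbit in Darboux charts, with the same derivatives along it. Such maps have small periodic discs. So the nonergodic maps are dense. For $q=2$, $\alpha=1$ and fixed $\gamma,C$, condition \eqref{rapid} defines a closed set of ergodic maps, which is therefore nowhere dense. Countably many of these sets cover the rapidly mixing maps. The last assertion follows from Corollary~\ref{prevalent} and the fact that Haar meager sets are meager.
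\end{proof}

The particular rate in Theorem~\ref{main} comes from the factor $\exp(C\log^2J)$ in Lemma~\ref{returns}. Example~\ref{elliptic} leaves room for an improvement.

\begin{prob}
Is there $\eta>0$ such that almost every element of $G$ satisfies \eqref{rapid} with $\rho(n)=\exp(-n^\eta)$?
\end{prob}

The passage from Haar null to Haar meager in Corollary~\ref{prevalent} uses that weak mixing is a $G_\delta$ property. It does not apply to mixing.

\begin{prob}
Do the elements of $G$ which are not mixing form a Haar meager set?
\end{prob}

A negative answer to the last problem would give a dynamical example of the kind asked for in \cite[Problem 5]{darji}.

\begin{prob}
Is the meager set of Example~\ref{category} Haar meager?
\end{prob}

\end{document}
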